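\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\lcp}{lcp}

\title{Tight Approximation Bounds for Inventory Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to constant factors, the approximability of the submodular joint replenishment problem and of the inventory routing problem. In both, demands for $N$ items must be met over $T$ days at minimum ordering and holding cost. The best ratio known for either problem was $O(\log\log\min(N,T))$, due to Bosman and Olver.

For submodular joint replenishment we give a deterministic $O(\log\log\log\min(N,T))$-approximation, and we show that this is optimal among algorithms making polynomially many value queries. For inventory routing we show that the ratio of Bosman and Olver is optimal unless NP has randomized quasi-polynomial time algorithms, and that every constant ratio is NP-hard. The lower bounds hold for linear holding costs and come with matching integrality gaps.
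\end{abstract}

\section{Introduction}

Deterministic inventory models ask when to place orders, given that each order has a setup cost and that goods ordered early must be stored. The single-item case is solved by dynamic programming~\cite{WW}. In the \emph{joint replenishment problem} there are many items, and an order costs a common fee plus a fee for each item it contains. This problem is NP-hard~\cite{AJR} and has a $1.791$-approximation~\cite{BBC}.

The \emph{submodular joint replenishment problem (SJRP)} allows the cost of an order to be any monotone submodular function of its items. Cheung et al.~\cite{CELS} obtained constant ratios for tree, laminar and cardinality costs. Levi, Perakis and Zhang~\cite{LPZ} recently gave an $O(k)$-approximation for costs determined by weighted totals over $k$ categories of items.

In the \emph{inventory routing problem (IRP)} the items are points of a metric space, and an order costs the length of a shortest tour through its items and a depot. A constant ratio is known for periodic schedules~\cite{FNR}.

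For both problems, Nagarajan and Shi~\cite{NS} achieved the ratio $O(\log T/\log\log T)$ under polynomial holding costs. Bosman and Olver~\cite{BO} then achieved $O(\log\log\min(N,T))$ without that restriction. This has remained the best bound, and the existence of a constant-factor approximation has been open for both problems; see~\cite{LPZ}. We improve the bound for SJRP exponentially, and show that no further improvement is possible for either problem.

\begin{theorem}\label{thm:upper}
SJRP has a deterministic polynomial time approximation algorithm with ratio $O(\log\log\log\min(N,T))$, measured against the standard LP relaxation.
\end{theorem}

\begin{theorem}\label{thm:lower}
No algorithm for SJRP, even a randomized one, achieves the ratio $o(\log\log\log NT)$ with polynomially many value queries. The standard LP relaxation has integrality gap $\Omega(\log\log\log NT)$ on an infinite family of instances with coverage costs.
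\end{theorem}

\begin{theorem}\label{thm:irp}
It is NP-hard to approximate IRP within any constant. Unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(2^{\mathrm{polylog}\,n})$, no polynomial time algorithm achieves the ratio $o(\log\log NT)$. The standard LP relaxation has integrality gap $\Omega(\log\log NT)$ on an infinite family of instances.
\end{theorem}

Theorems~\ref{thm:lower} and~\ref{thm:irp} hold even if every item has one demand and a holding cost proportional to the time in storage.

Several earlier works supply ideas that we use. Our algorithm starts from the framework of~\cite{BO}, which merges and truncates fractional orders under the Lov\'asz extension. Replacing a day by the depth at which it leaves a path in a tree is a device from the interior point problem in differential privacy, where it gives both lower bounds~\cite{BNSV} and algorithms~\cite{KLMNS}. Lemma~\ref{lem:online} is similar in spirit to the lower bound for private threshold monitoring~\cite{CLNSS}. We hide a cheap solution from an oracle algorithm by the method of~\cite{GHIM,SF}. The IRP construction repeats a covering instance on many scales, as in the hardness proof for priority Steiner tree~\cite{CGNS}, and uses lattice directions to make paths rigid, as in~\cite{Hesse}.

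A close relative of SJRP is submodular facility location. It has an $O(\log\log n)$-approximation for $n$ clients~\cite{Abbasi}, which Elmachtoub, Natura and Neuwohner~\cite{ENN} recently proved optimal in the value oracle model. By Theorem~\ref{thm:upper}, the linear order of time makes SJRP easier.

\section{Preliminaries, model and technical overview}

Logarithms have base $2$, iterated logarithms are taken to be at least $1$, and $[k]=\{1,\dots,k\}$. For a vector $x$ and a scalar $c$, the vectors $x\wedge c$ and $(x-c)^+$ have entries $\min(x_v,c)$ and $\max(x_v-c,0)$.

An instance has a set $V$ of $N$ items, $T$ days, and a monotone subadditive ordering cost $f:2^V\to\mathbb R_{\ge0}$ with $f(\emptyset)=0$. A \emph{demand} $e=(v,t)$ must be served by an order containing $v$ on a day $s\le t$. This incurs a holding cost $h_e(s)\ge0$, which as usual is nonincreasing in $s$. Holding costs are \emph{linear} if each $h_e(s)$ is proportional to $t-s$. We choose an order $S_s\subseteq V$ for each day $s$, and minimize $\sum_s f(S_s)$ plus the holding costs.

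In SJRP, $f$ is a \emph{polymatroid function}, meaning that it is also submodular, and it is given by a value oracle. In IRP we follow~\cite{BO} and let $f(S)$ be the length of a shortest tree containing $S$ and a root. Using tours instead changes costs by a factor of at most $2$. The standard relaxation is
\begin{equation}\label{eq:lp}
\begin{aligned}
\text{minimize}\quad&\sum_{s,S}f(S)\,y_s^S+\sum_{e,s}h_e(s)\,x_e^s\\
\text{subject to}\quad&\sum_{s\le t}x_e^s=1,\qquad x_e^s\le\sum_{S\ni v}y_s^S\qquad\text{for all } e=(v,t),\ s\le t,\\
&x,y\ge0.
\end{aligned}
\end{equation}
For SJRP it can be solved in polynomial time~\cite{CELS,NS}.

In the associated problem of \emph{cover over time} there are no holding costs. Instead each demand has a \emph{window}, an interval of days in which it must be served. A fractional cover is a vector $y$ that orders each demand's item to a total extent of at least $1$ in its window.

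For a set function $g$ with $g(\emptyset)=0$ and a vector $x\ge0$, the Lov\'asz extension is
\[
\hat g(x)=\int_0^\infty g(\{v:x_v\ge\theta\})\,d\theta .
\]
It is linear in $g$ and positively homogeneous in $x$. If $g$ is monotone, then so is $\hat g$, and $\hat g(x)\ge c\,g(\{v:x_v\ge c\})$. If $g$ is submodular, then $\hat g$ is convex~\cite{Lovasz} and hence subadditive. Splitting the integral for $\hat g(a+b)$ at $c$ then gives
\begin{equation}\label{eq:carry}
\hat g(a)+\hat g(b)\ \ge\ \hat g\big((a+b)\wedge c\big)+\hat g\big((a+b-c)^+\big).
\end{equation}

Our algorithm passes through problems in which the cost function depends on the day.

\begin{definition}
A \emph{rounding instance} consists of a polymatroid function $g_t$ and a vector $x^t\ge0$ for each day $t=0,\dots,T-1$, with $\sum_t x_v^t\ge1$ for every element $v$. Its \emph{value} is $\sum_t\hat g_t(x^t)$. The \emph{span} of $v$ is the smallest interval containing all days $t$ with $x_v^t>0$. A \emph{rounding} is a sequence of sets $(S_t)$ such that each $v$ lies in $S_t$ for some $t$ in its span. Its cost is $\sum_t g_t(S_t)$.

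The instance is \emph{stationary} if all $g_t$ are equal, and \emph{increasing} if each $g_t-g_{t-1}$ is a monotone set function. Its \emph{rise} is $\sum_{t\ge1}\max_S\,(g_t(S)-g_{t-1}(S))$.
\end{definition}

We may assume that $\sum_t x_v^t=1$, by scaling entries down. We may also assume that $T$ is a power of two, by appending days with zero vectors and copies of the last function. When several sets are ordered on one day we pay for each of them, which by subadditivity only overestimates the cost.

\begin{theorem}\label{thm:round}
For a stationary instance of value $C$, a rounding of cost $O(C\log\log\log T)$ can be found in deterministic polynomial time.
\end{theorem}

Each of the three logarithms comes from a separate step. In Section~\ref{sec:reduce} we reduce a stationary instance to an increasing one with $O(\log T)$ days, and that one to instances of rise $O(C)$ with $O(\log\log T)$ days. Both reductions lose only a constant factor. They rest on~\eqref{eq:carry}: when two fractional orders are merged, the overflow above a cap can be set aside as a separate order at no extra cost. In Section~\ref{sec:alg} we round instances of small rise, losing a factor logarithmic in their number of days. Section~\ref{sec:lower} retraces these steps backwards to prove Theorem~\ref{thm:lower}. Section~\ref{sec:irp} treats IRP.

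\section{Reducing to structured covering problems}\label{sec:reduce}

\subsection{Removing holding costs and bounding the time horizon}

We first deduce Theorem~\ref{thm:upper} from Theorem~\ref{thm:round}. The two reductions involved follow~\cite{NS} and~\cite{BO}, respectively.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Solve~\eqref{eq:lp}. Regard $f$ as a function on sets of demands, by applying it to their items. It is still a polymatroid function, and $\hat f(x^s)\le\sum_S f(S)y_s^S$. Let the window of $e=(v,t)$ consist of the days $s\le t$ with $h_e(s)\le2\sum_{s'}h_e(s')x_e^{s'}$. This is an interval, and by Markov's inequality it carries at least half the mass of $x_e$. Delete the mass outside the windows and double the rest. It now suffices to serve all demands within their windows at cost $O(\log\log\log\min(N,T))\sum_s\hat f(x^s)$. By Theorem~\ref{thm:round}, we only need to reduce the horizon to $N^2$, where we may assume $N\ge2$.

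Items with $f(\{v\})=0$ can be ordered daily for free. Let $D_j$ be the set of demands whose item has $N^j\le f(\{v\})<N^{j+1}$. For every set $S$ of demands we have $\sum_jf(S\cap D_j)\le3f(S)$. Indeed, if $j$ is the largest index with $S\cap D_j\neq\emptyset$, then the terms $j$ and $j-1$ are each at most $f(S)$, and the others total at most $N\cdot N^{j-1}\le f(S)$. So at the loss of a factor $3$ we can treat each $D_j$ separately.

Restrict $x$ to $D_j$, and put $\lambda=N^j$ and $\kappa_t=\hat f(x^t)\ge\lambda\max_e x_e^t$. Mark day $t$ if $(\sum_{s<t}\kappa_s,\sum_{s\le t}\kappa_s]$ contains a multiple of $\lambda$. There are at most $\sum_t\kappa_t/\lambda$ marked days, and every window contains one. Move each positive entry $x_e^t$ of an unmarked day to the previous or the next marked day, choosing one in the window of $e$. This at most doubles the value. Then delete the unmarked days.

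Finally, order all of $D_j$ on every $N^2$-th remaining day. Since $f(D_j)\le N^2\lambda$, this costs at most $\sum_t\kappa_t$. The unserved demands split into instances on disjoint stretches of fewer than $N^2$ days.
\end{proof}

\subsection{Compressing the time horizon}

Fix an increasing instance of value $C$ with $T=2^H$ and $\sum_tx_v^t=1$ for all $v$. Write $x(I)=\sum_{t\in I}x^t$. The dyadic intervals of \emph{depth} $s\in\{0,\dots,H\}$ partition the days into $2^s$ equal parts. We write such an interval as $I=[\ell(I),r(I))$. If $|I|>1$, its left and right halves are $I^-$ and $I^+$, and $m(I)=r(I^-)=\ell(I^+)$. If $I=\{t\}$, then $m(I)=t$.

Define the \emph{carry} $c^I=x(I)\wedge\frac12$ and the \emph{overflow}
\[
o^I=\begin{cases}x^t-c^I&\text{if }I=\{t\},\\
c^{I^-}+c^{I^+}-c^I=(c^{I^-}+c^{I^+}-\tfrac12)^+&\text{otherwise.}\end{cases}
\]
By telescoping, $\sum_Io_v^I=\frac12$ for every $v$. Let $V_I=\{v:x_v(I)>\frac12\}$. The intervals $I$ with $v\in V_I$ form a chain $I_0(v)\supset\dots\supset I_{d(v)}(v)$, indexed by depth. For $|I|>1$ we have $o^I\le c^{I^-}$ and $o^I\le c^{I^+}$, so positive overflow requires mass in both halves. Hence, for every $I$,
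\begin{equation}\label{eq:span}
o_v^I>0\quad\Longrightarrow\quad v\in V_I\text{ and $m(I)$ lies in the span of $v$.}
\end{equation}

For $|I|>1$ and disjoint sets $A,B$, put
\[
\rho_I(A,B)=g_{\ell(I)}(A)+g_{m(I)}(B)-g_{\ell(I)}(A\cup B).
\]
This is nondecreasing in $A$ and in $B$, because $g_{\ell(I)}$ is submodular and $g_{m(I)}-g_{\ell(I)}$ is monotone.

\begin{lemma}\label{lem:overflow}
We have $\sum_I\hat g_{m(I)}(o^I)\le C$ and $\sum_{|I|>1}\rho_I(V_{I^-},V_{I^+})\le2C$.
\end{lemma}

\begin{proof}
Let $\Phi(I)=\hat g_{\ell(I)}(c^I)$. For $I=\{t\}$ put $\Delta_I=\hat g_t(x^t)-\Phi(I)=\hat g_t(o^I)$, and otherwise put $\Delta_I=\Phi(I^-)+\Phi(I^+)-\Phi(I)$. Then $\sum_I\Delta_I\le C$ by telescoping.

Fix $I$ with $|I|>1$. Write $g=g_{\ell(I)}$, $h=g_{m(I)}-g$, $a=c^{I^-}$ and $b=c^{I^+}$, so that
\[
\Delta_I=\big[\hat g(a)+\hat g(b)-\hat g(c^I)\big]+\hat h(b).
\]
The bracket is at least $\hat g(o^I)$ by~\eqref{eq:carry}, and $\hat h(b)\ge\hat h(o^I)$ since $h$ is monotone. This proves the first bound.

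Now let $A=V_{I^-}$ and $B=V_{I^+}$, and consider the polymatroid function $g'(S)=g(S\cup A\cup B)-g(A\cup B)$. The vectors $a$, $b$ and $c^I$ are at most $\frac12$, with equality on $A$, $B$ and $A\cup B$ respectively. Submodularity, applied to each level set, gives
\[
\hat g(a)\ge\tfrac12g(A)+\hat g'(a),\qquad
\hat g(b)\ge\tfrac12g(B)+\hat g'(b),\qquad
\hat g(c^I)=\tfrac12g(A\cup B)+\hat g'(c^I).
\]
Moreover $\hat g'(c^I)\le\hat g'(a)+\hat g'(b)$ and $\hat h(b)\ge\frac12h(B)$. Therefore $\Delta_I\ge\frac12\rho_I(A,B)$.
\end{proof}

In both of the following reductions, depths become the days of a new instance.

\begin{lemma}\label{lem:first}
A stationary instance of value $C$ on $2^H$ days reduces to an increasing instance of value at most $2C$ on $H+1$ days. A rounding of the latter yields one of the former at no more than three times the cost.
\end{lemma}

\begin{proof}
Let $f$ be the common cost function. For each $v$ choose $t_v\in I_{d(v)}(v)$ with $x_v^{t_v}>0$. Define
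\[
g'_s(S)=\sum_{I\text{ of depth }s}f(\{v\in S:t_v\in I\}),\qquad y^s=2\sum_{I\text{ of depth }s}o^I .
\]
For disjoint $A,B$ the function $S\mapsto f(S\cap A)+f(S\cap B)-f(S\cap(A\cup B))$ is monotone, so this instance is increasing. By~\eqref{eq:span}, $o^I$ is supported on $\{v:t_v\in I\}$. Hence the value is $2\sum_I\hat f(o^I)\le2C$.

Given a rounding $(S_s)$, take each $I$, say of depth $s$, and order $\{v\in S_s:t_v\in I\}$ on the days $\ell(I)$, $m(I)$ and $r(I)-1$. To check feasibility, fix $v$. There are depths $s_0\le s$ with $y_v^{s_0}>0$ and $v\in S_s$. Let $J\supseteq I$ be the intervals of these depths containing $t_v$, so that $o_v^J>0$. If $I=J$, we are done by~\eqref{eq:span}. Otherwise $I$ lies in one half of $J$, while $v$ has mass in both halves. The span of $v$ then contains $t_v\in I$ and a day outside $I$, so it contains the first or the last day of $I$.
\end{proof}

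\begin{lemma}\label{lem:second}
An increasing instance of value $C$ on $2^H$ days reduces to two instances on $H+1$ days, each of value at most $6C$ and rise at most $2C$. Roundings of these two yield a rounding of the original at an additional cost of at most $6C$.
\end{lemma}

\begin{proof}
For every $I$, order $\{v:o_v^I\ge\frac16\}$ on day $m(I)$. By~\eqref{eq:span} these elements are served, and by Lemma~\ref{lem:overflow} the cost is at most $6C$.

We build one instance for each of the endpoint maps $p\in\{\ell,r\}$. Put $g_T=g_{T-1}$ and
\[
g^p_s(S)=\sum_{I\text{ of depth }s}g_{p(I)}(S\cap V_I).
\]
Let $y_v^{p,s}=6\,o_v^{I_{s-1}(v)}$ if $1\le s\le d(v)$ and $p(I_s(v))=m(I_{s-1}(v))$, and let $y_v^{p,s}=0$ otherwise. An unserved $v$ has total overflow more than $\frac13$ on $I_0(v),\dots,I_{d(v)-1}(v)$. So $\sum_sy_v^{p,s}\ge1$ for some $p$, and we place $v$ in that instance.

Each $J$ with $|J|>1$ has exactly one half $I$ with $p(I)=m(J)$. This half contributes at most $6\hat g_{m(J)}(o^J)$ to the value of $(g^p,y^p)$, and the other half contributes nothing. Thus the value is at most $6C$.

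To bound the rise, fix $S$ and an interval $I$ of depth $s<H$. Abbreviate $m(I),r(I)$ to $m,r$. The sets $A=S\cap V_{I^-}$ and $B=S\cap V_{I^+}$ are disjoint subsets of $S\cap V_I$. For $p=\ell$, the terms of $I$ and its halves contribute at most $\rho_I(A,B)$ to $g^p_{s+1}(S)-g^p_s(S)$. For $p=r$ they contribute at most
\[
g_m(A)+g_r(B)-g_r(A\cup B)\le g_m(A)+g_m(B)-g_m(A\cup B)\le\rho_I(A,B),
\]
where both inequalities use that the instance is increasing. Since $\rho_I(A,B)\le\rho_I(V_{I^-},V_{I^+})$, the rise is at most $2C$ by Lemma~\ref{lem:overflow}.

Given a rounding $(S_s)$ of instance $p$, order $S_s\cap V_I$ on day $p(I)$, for each $s$ and each $I$ of depth $s$ with $p(I)<T$. This costs no more than the rounding. Each $v$ in the instance lies in some $S_s$ with $s_1\le s\le s_2$ and $y_v^{p,s_1},y_v^{p,s_2}>0$. In particular $s\le d(v)$. The days $p(I_{s_1}(v))$ and $p(I_{s_2}(v))$ lie in the original span of $v$ by~\eqref{eq:span}. The day $p(I_s(v))$ lies between them, because the intervals are nested.
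\end{proof}

\subsection{From laminar windows to linear holding costs}

The following lemma lets us prove our lower bounds for cover over time.

\begin{lemma}\label{lem:linear}
Consider an instance of cover over time with one window per item. Suppose the windows form a laminar family whose chains have at most $h$ members. Given $c>0$ and an integer $k\ge1$, we can construct, without evaluating $f$, an inventory instance with the same items and ordering cost, linear holding costs, and at most $T(kNT)^h$ days, such that:
\begin{enumerate}
\item[(i)] every integral or fractional cover gives a solution of the same kind costing at most $c$ more;
\item[(ii)] every integral solution of cost less than $kc$ gives a cover of no greater cost.
\end{enumerate}
\end{lemma}

\begin{proof}
The height of a window is the largest size of a chain in which it is the largest member. Insert new days so that each original day $t$ comes $(kNT)^i$ days after its predecessor, where $i$ is the greatest height of a window starting at $t$, or $0$ if there is none. By laminarity, a window of height $i$ now has length at most $T(kNT)^{i-1}$. Give its item a demand on the last day of the window, with a holding cost of $kc/(kNT)^i$ per day.

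Service within the window then incurs a holding cost of at most $c/N$, which gives (i). Service on or before the original day preceding the window incurs at least $kc$. So for (ii) it suffices to postpone each order on a new day to the next original day.
\end{proof}

\section{Submodular cover over time}\label{sec:alg}

\begin{lemma}\label{lem:rise}
For an instance of value $C$ and rise $R$ on $T=2^L$ days, with $L\ge1$, a rounding of cost $O(L(C+R))$ can be found in polynomial time.
\end{lemma}

Applying Lemmas~\ref{lem:first}, \ref{lem:second} and~\ref{lem:rise} in turn proves Theorem~\ref{thm:round}. The rest of this section proves Lemma~\ref{lem:rise}.

A dyadic interval of \emph{level} $h$ is an interval $[i2^h,(i+1)2^h)$ with $i\ge0$ an integer; we allow $h>L$. For such an interval $I$ and an integer $c\ge1$, let $P_c(I)$ be the set of days that precede $I$ in the dyadic interval of level $h+4c$ containing $I$. The algorithm is as follows.

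\medskip
\begin{algorithmic}[1]
\State $z\gets7Lx$.
\State On each day $t$, order $\{v:z_v^t\ge1\}$.\label{step:atom}
\For{each power of two $c$ with $1\le c\le L$}
\For{each dyadic $I\subseteq[0,T)$ whose level is divisible by $c$}
\State On day $\max I$, order $S_{c,I}=\{v:z_v(I)\ge c\text{ and }z_v(P_c(I))\ge c\}$.
\EndFor
\EndFor
\end{algorithmic}

\paragraph{Feasibility.}
Suppose that $v$ is not ordered in its span, and let $e$ be the last day of the span. We measure mass by $z_v$. Every day has mass less than $1$, and $v\notin S_{c,I}$ whenever $I\subseteq[0,e)$. Taking $c=1$ shows that no dyadic interval in $[0,e)$ has mass at least $1$ in both halves. So passing from such an interval to its heavier half loses less than one unit of mass. In particular, if it has level $h$, its mass is less than $h+1$.

The binary expansion of $e$ partitions $[0,e)$, from left to right, into blocks $B_{L-1},\dots,B_0$, where $B_h$ is empty or dyadic of level $h$. Let $\mu_h=z_v(B_h)$, and put $\mu_h=0$ for $h\ge L$. Then $\sum_h\mu_h>7L-1\ge6L$. Choose $h\in\{0,\dots,3L\}$ maximizing $2h+\sum_{i\ge h}\mu_i$. The maximum exceeds $6L$, so $h<L$. Comparing with $h+\Delta$ gives
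\begin{equation}\label{eq:dense}
\mu_h+\dots+\mu_{h+\Delta-1}\ge2\Delta\qquad\text{for }1\le\Delta\le2L.
\end{equation}
Thus $2\le\mu_h<L$. Let $c$ be the power of two with $2c\le\mu_h<4c$.

Starting from $B_h$, pass to the heavier half at most $c-1$ times, to reach an interval $I$ whose level $h'$ is divisible by $c$. Its mass is at least $c$. By~\eqref{eq:dense} with $\Delta=3c$, the blocks $B_{h+1},\dots,B_{h+3c-1}$ have total mass more than $2c$. They precede $B_h$, and share with it a dyadic interval of level $h+3c\le h'+4c$. So they lie in $P_c(I)$. Hence $v\in S_{c,I}$, a contradiction.

\paragraph{Cost analysis.}
Step~\ref{step:atom} costs at most $7LC$. Now fix $c$. For an interval $J$ of days, put
\[
\Phi(J)=\hat g_{\max J}\big(z(J)\wedge c\big),\qquad
R(J)=\sum_{t\in J,\ t\ge1}\max_S\,(g_t(S)-g_{t-1}(S)).
\]
Suppose that $I$ immediately follows a nonempty interval $P$. Then $\hat g_{\max I}(z(P)\wedge c)\le\Phi(P)+cR(I)$, so~\eqref{eq:carry} gives
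\begin{equation}\label{eq:append}
c\,g_{\max I}\big(\{v:z_v(P)\ge c,\ z_v(I)\ge c\}\big)\le\Phi(P)+\Phi(I)-\Phi(P\cup I)+cR(I).
\end{equation}

Fix $a\in\{0,c,2c,3c\}$ and form a tree whose leaves are the days. Its successive layers above the leaves are the nonempty intersections of $[0,T)$ with the dyadic intervals of levels $a,a+4c,a+8c,\dots$, ending with the first level above $L$. There are at most $L/(4c)+2$ such layers. Assemble each node by appending its children from left to right, and sum~\eqref{eq:append} over all these operations.

The terms $\Phi$ telescope to at most $\sum_t\Phi(\{t\})\le7LC$. The terms $R(I)$ total at most $R$ per layer. The left sides include $c\,g_{\max I}(S_{c,I})$ for every $I$ of level congruent to $a$ modulo $4c$ with $P_c(I)\ne\emptyset$. Summing over the four values of $a$, the sets $S_{c,I}$ cost at most
\[
\frac{28LC}{c}+\Big(\frac Lc+8\Big)R .
\]
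Summing over the powers of two $c\le L$, the whole rounding costs at most $63LC+10LR$. This proves Lemma~\ref{lem:rise}, and with it Theorems~\ref{thm:round} and~\ref{thm:upper}. \qed

\section{A lower bound for submodular cover over time}\label{sec:lower}

Fix a large integer $k$. A \emph{selector} on a finite linearly ordered set assigns to each $k$-subset $X$ an element $\sigma(X)$ with $\min X\le\sigma(X)\le\max X$. We construct random sets on which every selector takes many values.

Strings are ordered lexicographically, with a prefix preceding its extensions. We write $\gamma_{\le j}$ for the prefix of $\gamma$ of length $j$, and $\lcp$ for the length of the longest common prefix of two strings. Note that
\begin{equation}\label{eq:lex}
\gamma_{\le i}\le z\le\gamma_{\le j}\quad\Longrightarrow\quad i\le\lcp(z,\gamma)\le j.
\end{equation}

\subsection{The construction}

Let $\Omega_1$ be the set of binary strings of lengths $1,\dots,2k$, and let $n_1=|\Omega_1|$. Let $Y_1$ be the set of nonempty prefixes of a uniformly random $b\in\{0,1\}^{2k}$. For a selector $\sigma$ on $\Omega_1$, define
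\[
G_1(\sigma,Y)=\{\sigma(X):\text{every $u\in X$ with $u\le\sigma(X)$ lies in $Y$}\}.
\]

\begin{lemma}\label{lem:online}
For every selector $\sigma$ on $\Omega_1$, we have $\E|G_1(\sigma,Y_1)|\ge k/2$.
\end{lemma}

\begin{proof}
Let $A_i=G_1(\sigma,\{b_{\le1},\dots,b_{\le i}\})$. These sets increase from $A_0=\emptyset$ to $A_{2k}=G_1(\sigma,Y_1)$, and $A_i$ depends only on $b_{\le i}$. Say that $z\in A_i\setminus A_{i-1}$ \emph{blocks} each index $j\ge i$ for which $b_{\le j}$ is a prefix of $z$. Given $b_{\le i}$, it blocks at most $1+\frac12+\frac14+\dots\le2$ indices in expectation. So the expected number of blocked indices is at most $2\E|A_{2k}|$.

It remains to show that fewer than $k$ indices are unblocked. Otherwise let $X$ consist of the prefixes $b_{\le j}$ for $k$ unblocked indices, and let $z=\sigma(X)$. Let $b_{\le j}$ be the last element of $X$ that is at most $z$. Then $z\in A_j$, and $b_{\le j}$ is a prefix of $z$ by~\eqref{eq:lex}. So $z$ blocks $j$, a contradiction.
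\end{proof}

In $G_1$, the set $X$ is unconstrained beyond $\sigma(X)$. We next replace this moving threshold by a single random one. Identify $\Omega_1$ with $[n_1]$, preserving order. Let $\Omega_2$ be the set of strings over $[n_1]$ of lengths $1,\dots,2n_1+2$, and let $n_2=|\Omega_2|$. Choose a string $\beta$ of full length uniformly and independently of $Y_1$. Put $Y_2=\{\beta_{\le2j}:j\in Y_1\}$ and
\[
G_2(\sigma,Y_2,\beta)=\{\sigma(X):\sigma(X)\le\beta,\text{ and every $u\in X$ with $u\le\beta$ lies in $Y_2$}\}.
\]

\begin{lemma}\label{lem:cutoff}
For every selector $\sigma$ on $\Omega_2$, we have $\E|G_2(\sigma,Y_2,\beta)|\ge k/2-1$.
\end{lemma}

\begin{proof}
For a string $\gamma$ of full length and a $k$-subset $X$ of $[n_1]$, let $\gamma[X]=\{\gamma_{\le2i}:i\in X\}$. By~\eqref{eq:lex},
\[
\sigma_\gamma(X)=\big\lceil\tfrac12\lcp(\sigma(\gamma[X]),\gamma)\big\rceil
\]
is a selector on $[n_1]$. Fix $Y_1$ and $j\in[n_1]$, and call $\gamma$ \emph{good} if $j\in G_1(\sigma_\gamma,Y_1)$.

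Suppose that some good $\gamma$ agrees with $\beta$ in the first $2j+1$ symbols and has a larger symbol in position $2j+2$. Let $X$ witness that $\gamma$ is good, and let $z=\sigma(\gamma[X])$. Since $z\le\gamma$ and $\lcp(z,\gamma)\in\{2j-1,2j\}$, we have $z\le\beta$ and $\lceil\frac12\lcp(z,\beta)\rceil=j$. For $i\in X$, the string $\gamma_{\le2i}$ lies in $Y_2$ if $i\le j$, and exceeds $\beta$ if $i>j$. Hence $z\in G_2(\sigma,Y_2,\beta)$. Different values of $j$ give different strings $z$.

Condition on $\beta_{\le2j+1}$. If $\beta$ is good, then such a $\gamma$ exists unless $\beta_{2j+2}$ is the largest symbol in that position among the good extensions of $\beta_{\le2j+1}$. This exception has probability at most $1/n_1$. So $j$ contributes an element of $G_2$ with probability at least $\Pr[j\in G_1(\sigma_\beta,Y_1)]-1/n_1$. Sum over $j$ and apply Lemma~\ref{lem:online} to $\sigma_\beta$, which is independent of $Y_1$.
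\end{proof}

Now identify $\Omega_2$ with $[n_2]$ in \emph{reverse} order. This does not change the notion of a selector. Thus $\beta\in[n_2]$, and
\[
G_2(\sigma,Y_2,\beta)=\{\sigma(X):\sigma(X)\ge\beta,\ X\subseteq Y_2\cup[\beta-1]\}.
\]
The last step makes the set $[\beta-1]$ cheap, by sharing it among many copies of $Y_2$.

Let $K=n_2^k$. The \emph{days} are the strings over $[K]$ of lengths $1,\dots,n_2$. The \emph{items} are the sets $\gamma\langle X\rangle=\{\gamma_{\le j}:j\in X\}$, where $\gamma\in[K]^{n_2}$ and $X$ is a $k$-subset of $[n_2]$. The window of an item consists of all days having its shortest member as a prefix. These windows are laminar, and their chains have at most $n_2\le\log T$ members. There are at most $T^k$ items, and $\log\log\log T=O(k)$.

Choose $\pi\in[K]^{n_2}$ uniformly and independently of $(Y_2,\beta)$. Let $\pi^a$ be $\pi$ with its symbol in position $\beta$ replaced by $a$. Define the random set of days
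\[
Y=\{\pi^a_{\le j}:a\in[K],\ j\in Y_2\cup[\beta-1]\}.
\]
It has at most $T^3$ possible values, and $|Y|\le2kK+n_2\le3kK$.

\begin{lemma}\label{lem:many}
Let $\sigma$ assign to every item a day in its window, and let $\sigma(Y)$ be the set of days assigned to items contained in $Y$. Then $\E|\sigma(Y)|\ge K(k/2-2)$.
\end{lemma}

\begin{proof}
For every $\gamma\in[K]^{n_2}$,
\[
\sigma_\gamma(X)=\min\{\lcp(\sigma(\gamma\langle X\rangle),\gamma),\ \max X\}
\]
is a selector on $[n_2]$. Call $X$ \emph{lucky} for $\gamma$ if the first term exceeds the second. The item $\gamma\langle X\rangle$ depends only on $\gamma_{\le\max X}$. So for uniform $\gamma$ each $X$ is lucky with probability at most $1/K$, and the expected number of lucky sets is at most $1$.

Take $j\in G_2(\sigma_{\pi^a},Y_2,\beta)$ with a witness $X$ that is not lucky for $\pi^a$. Then $z=\sigma(\pi^a\langle X\rangle)$ lies in $\sigma(Y)$, and $\lcp(z,\pi^a)=j\ge\beta$. The string $z$ determines $a=z_\beta$, and then $j$. So distinct pairs $(a,j)$ give distinct days. For uniform $a$, the string $\pi^a$ is uniform and independent of $(Y_2,\beta)$. By Lemma~\ref{lem:cutoff}, the expected number of such pairs is at least $K(k/2-1-1)$.
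\end{proof}

\subsection{Integrality gap and query complexity}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $f(S)$ be the probability that $Y$ contains some item of $S$. This is a weighted coverage function. Serving the items according to $\sigma$ costs $\E|\sigma(Y)|\ge K(k/2-2)$. A fractional cover can instead order, on each day $t$, the set of all items containing $t$ to the extent $1/k$. This costs at most $\E|Y|/k\le3K$. The gap is thus $\Omega(k)$.

For the query bound, put $B=kT$ and replace each item by $BT$ copies. Each copy independently picks a uniformly random member of its item. Let $R_t$ be the set of copies that pick $t$. For a set $S$ of copies, let $S_Y$ consist of those whose item is contained in $Y$. Define the polymatroid functions
\[
f_0(S)=\E_Y\min\{B,|S_Y|\},\qquad
f_1(S)=\E_Y\min\Big\{B,\sum_t\min\{2B/k,\,|S_Y\cap R_t|\}\Big\}.
\]
Any cover serves at least $B$ copies of each item on a common day of its window. So under $f_0$ it costs at least $BK(k/2-2)$, by Lemma~\ref{lem:many}. Under $f_1$, the cover $(R_t)$ costs at most $(2B/k)\E|Y|\le6BK$.

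Fix $S$ and a value of $Y$, and choose $S'\subseteq S_Y$ of size $\min\{B,|S_Y|\}$. Each $|S'\cap R_t|$ has mean at most $B/k$. By a Chernoff bound, it exceeds $2B/k$ with probability at most $e^{-T/3}$. If this happens for no $t$, the expressions inside the two expectations agree. Hence $\Pr[f_1(S)\ne f_0(S)]\le T^4e^{-T/3}$ for each fixed $S$.

Consider an algorithm that makes $2^{o(T)}$ queries, counting the sets it outputs among them. Fix its random bits and run it on $f_0$. By a union bound, with probability $1-o(1)$ all answers agree with $f_1$. In that case it behaves identically on $f_1$, and returns a cover of cost at least $BK(k/2-2)$. So for some choice of $(R_t)$, its ratio is $\Omega(k)$ with probability $1-o(1)$.

Finally, apply Lemma~\ref{lem:linear} with $c=3K$ for the gap instance, and with $c=6BK$ for the oracle instance. Both ratios remain $\Omega(k)$. The resulting numbers of items and days are $2^{O(k\log^2T)}$. Any polynomial in this quantity is $2^{o(T)}$, and its triple logarithm is $O(k)$.
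\end{proof}

\section{Steiner tree over time}\label{sec:irp}

Cover over time with the ordering cost of IRP is called \emph{Steiner tree over time}~\cite{BO}. We reduce the hitting set problem to it. A hypergraph $(A,\mathcal E)$ with $|A|\ge2$ is \emph{$b$-bounded}, where $b\ge2$, if its edges are nonempty and have size at most $b$, and every vertex lies in at most $b$ edges.

\begin{theorem}\label{thm:transfer}
From a $b$-bounded hypergraph we can construct, in time $|A|^{b^{O(1)}}$, a number $U>0$ and an instance of Steiner tree over time with the following properties.
\begin{enumerate}
\item[(i)] Each item has one window. The windows are laminar, with chains of size $b^{O(1)}$.
\item[(ii)] If $A$ can be partitioned into $Q$ hitting sets, then some cover costs at most $U/Q$. If all edges have size at least $Q$, then some fractional cover costs at most $U/Q$.
\item[(iii)] If $\alpha\ge1/b$ and every hitting set has size at least $\alpha|A|$, then every cover costs at least $\alpha U/8$.
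\end{enumerate}
The construction is randomized, and (iii) holds with probability at least $3/4$. For constant $b$ it can be made deterministic.
\end{theorem}

The instance consists of long paths, glued together according to the hypergraph on many different scales. A cheap solution that follows these paths misses many items on every scale. We will show that on some scale it cannot afford the deviations needed to collect them.

\subsection{The construction}

Set
\[
\nu=b^2,\quad m=4\nu^5+1,\quad w=6\nu,\quad D=w^2(m+1),\quad P=m^D,\quad Z=(\mathbb Z/2P\mathbb Z)^\nu .
\]
Greedy coloring gives a map $\theta:A\to[\nu]$ that is injective on every edge, and a map $\chi:\mathcal E\to[\nu]$ under which edges of equal color are disjoint.

The integers $0,\dots,P$ are \emph{positions}. Let $\lambda_j=m^{j-1}$ for $j\in[D+1]$. A position $0<p<P$ has \emph{class} $j$ if $\lambda_j$ is the largest power of $m$ dividing it. A \emph{cell} of class $j$ consists of the $m-1$ positions of class $j$ between two consecutive multiples of $\lambda_{j+1}$.

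The elements of $\Sigma=A\times Z$ are \emph{strands}. The strand $(a,z)$ has \emph{direction} $\theta(a)$, and its \emph{location} at position $p$ is $z+p\,\mathbf e_{\theta(a)}$, where $\mathbf e_i$ is the $i$th unit vector. For all $0<p<P$ and $z\in Z$, choose a color $\gamma(p,z)\in[\nu]$ uniformly and independently. Each edge $E$ with $\chi(E)=\gamma(p,z)$ gives a \emph{junction} at $p$, namely
\[
\{(a,z-p\,\mathbf e_{\theta(a)}):a\in E\}\subseteq\Sigma .
\]
The junctions at $p$ are disjoint. The strands of one junction have the same location at $p$ and distinct directions.

For each \emph{route} $\tau\in\Sigma^D$, take a path of unit-length edges on vertices $(0,\tau),\dots,(P,\tau)$. We call $\tau_j$ the $j$th strand of each of its edges. Merge all vertices at position $0$ into the root. For each position $p$ of class $j$, each junction at $p$, and each choice of $(\tau_i)_{i\ne j}$, merge the vertices $(p,\tau)$ with $\tau_j$ in the junction. The merged vertex is an \emph{item of class $j$}. Distances are those of the resulting graph.

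The days are the elements of $\Sigma^D$, in lexicographic order. The window of the item above consists of the days $t$ with $t_i=\tau_i$ for all $i<j$. Put $U=P|\Sigma|^D$. The size bound and (i) are immediate.

The path of route $\tau$, used on day $\tau$, serves all items on it at cost $P$. Suppose that $A$ is partitioned into hitting sets labelled by $\mathbb Z/Q\mathbb Z$, and give each strand $(a,z)$ the label of $a$. Every junction contains every label. So the routes whose $D$ labels sum to a given residue serve all items, and for some residue they cost at most $U/Q$. If all edges have size at least $Q$, we can use every route to the extent $1/Q$. This proves (ii).

From now on, assume the hypothesis of (iii).

\begin{lemma}\label{lem:sample}
With probability at least $3/4$, the following holds for every cell $\Pi$ and every $R\subseteq\Sigma$. At least $\frac{m-1}{\nu}\big(\frac\alpha2|\Sigma|-|R|\big)$ junctions at positions of $\Pi$ are disjoint from $R$.
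\end{lemma}

\begin{proof}
Let $\epsilon=1/(2\nu^2)$. For a cell $\Pi$ and sets $Z_1,\dots,Z_\nu\subseteq Z$, consider
\[
W=\{(p,z)\in\Pi\times Z:z-p\,\mathbf e_i\in Z_i\text{ for all }i\}.
\]
By Hoeffding's inequality, a given color appears on $W$ fewer than $|W|/\nu-\epsilon(m-1)|Z|$ times with probability at most $\exp(-2\epsilon^2(m-1)|Z|)=e^{-2\nu|Z|}$. There are at most $P\nu2^{\nu|Z|}$ choices of cell, sets and color, and $|Z|\ge P$. So with probability at least $3/4$ none of these events occurs. This condition depends only on $b$ and $\gamma$, so for constant $b$ we can find a suitable $\gamma$ by exhaustive search.

Now fix $\Pi$ and $R$. Let $R_{p,z}=\{a:(a,z-p\,\mathbf e_{\theta(a)})\in R\}$, and let $W_E$ be the set of $(p,z)\in\Pi\times Z$ with $E\cap R_{p,z}=\emptyset$. Since $\theta$ is injective on $E$, the set $W_E$ has the form above. Each $R_{p,z}$ misses at least $\alpha|A|-|R_{p,z}|$ edges, because adding one vertex per missed edge gives a hitting set. Therefore $\sum_E|W_E|\ge(m-1)(\alpha|\Sigma|-|R|)$.

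Every point of $W_E$ with color $\chi(E)$ gives a junction disjoint from $R$. The number of these junctions is thus at least
\[
\frac{m-1}{\nu}(\alpha|\Sigma|-|R|)-\epsilon(m-1)|Z||\mathcal E| .
\]
Finally, $|\mathcal E|\le b|A|$ and $\alpha\ge1/b$ give $\epsilon|Z||\mathcal E|\le\alpha|\Sigma|/(2\nu)$.
\end{proof}

\subsection{Cost analysis}

Fix $\gamma$ as in Lemma~\ref{lem:sample}, and take any cover. Doubling its trees gives, for each day, a closed walk from the root in the graph. Their total length $\Lambda$ is at most twice the cost of the cover. For each item, fix one visit to it on a day of its window, and call this moment its \emph{service}.

A \emph{$j$-move} is a subwalk that goes from a multiple of $\lambda_j$ to a neighboring multiple, and meets no multiple of $\lambda_j$ in between. Its \emph{weight} is $\lambda_j$, which is at most its length. Distinct $j$-moves do not overlap. A subwalk between multiples $p,p'$ of $\lambda_j$ contains every $j$-move that it overlaps, and these have total weight at least $|p'-p|$. So the total weights $\Lambda_j$ of all $j$-moves satisfy
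\[
\Lambda=\Lambda_1\ge\Lambda_2\ge\dots\ge\Lambda_{D+1}\ge0 .
\]

Away from the root, the $j$th strand of a walk can change only at a position of class $j$, and only within a junction. This has two consequences.
\begin{enumerate}
\item[(M1)] Strands $j,\dots,D$ are constant along a $j$-move.
\item[(M2)] Suppose a walk visits a multiple $p\ne0$ of $\lambda_j$ twice, with no $j$-move in between. Then it meets no other multiple of $\lambda_j$ in between. So its $j$th strand stays fixed or stays within one junction at $p$. If $p$ has class $j$, then strands $j+1,\dots,D$ stay fixed.
\end{enumerate}

The \emph{carrier} of an item of class $j$ is the last $j$-move that the walk has completed at the moment of its service. The carrier ends at the item's position. By (M2) it determines the item's junction and its strands $j+1,\dots,D$, while its day determines strands $1,\dots,j-1$. Hence distinct items of class $j$ have distinct carriers. If the carrier lies in an $i$-move with $i>j$, then so does the service.

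A $(j+1)$-move is \emph{straight} if the $j$th strands of all its $j$-moves have the same direction. These strands are then equal, by (M2) and because the directions in a junction are distinct. An item of class $j$ is \emph{exceptional} if its carrier lies in no straight $(j+1)$-move. Let $X_j$ be $\lambda_j$ times the number of these items, that is, the total weight of their carriers.

\begin{lemma}\label{lem:manyexc}
For every $j\in[D]$, we have $X_j\ge\frac1{2\nu}(\alpha U/2-\Lambda)$.
\end{lemma}

\begin{proof}
Fix a cell $\Pi$ of class $j$ and strands $(\tau_i)_{i\ne j}$. Consider the straight $(j+1)$-moves across $\Pi$ whose day agrees with $\tau$ in the coordinates below $j$, and whose strands agree with $\tau$ in the coordinates above $j$. Let $R$ be the set of $j$th strands of their $j$-moves. Each junction in $\Pi$ that is disjoint from $R$ gives, together with $(\tau_i)_{i\ne j}$, an exceptional item.

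There are $P|\Sigma|^{D-1}/\lambda_{j+1}$ choices of $\Pi$ and $(\tau_i)_{i\ne j}$. Each straight move contributes one strand for one choice, so the sizes $|R|$ total at most $\Lambda/\lambda_{j+1}$. Summing Lemma~\ref{lem:sample} over all choices gives $X_j\ge\frac{m-1}{m\nu}(\alpha U/2-\Lambda)$. The claim follows, since also $X_j\ge0$.
\end{proof}

\begin{lemma}\label{lem:fewexc}
For some $j\in[D]$, we have $X_j\le\Lambda/(2\nu)$.
\end{lemma}

\begin{proof}
Since $D=w^2(m+1)$, there is an index $J$ with $w<J\le D+1$ and
\[
\Xi:=\Lambda_{J-w}-\Lambda_J\le\frac{\Lambda}{w(m+1)} .
\]
Let $j$ range over $J-w,\dots,J-1$. For a $J$-move $\omega$, write the total weight of its $j$-moves as $\lambda_J+\xi_j(\omega)$, where $\xi_j(\omega)\ge0$. Let $\xi_j^{\rm out}$ be the weight of the $j$-moves outside all $J$-moves. Then
\begin{equation}\label{eq:excess}
\xi_j^{\rm out}+\sum_\omega\xi_j(\omega)=\Lambda_j-\Lambda_J\le\Xi .
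\end{equation}

Fix a $J$-move $\omega$, on day $t$ say. Let $\omega_j$ be the shortest subwalk of $\omega$ containing all its services of classes $j,\dots,J-1$. It is empty if there are none, and $\omega_J$ is empty. Thus $\omega_{j+1}\subseteq\omega_j$. We bound the weight of the carriers in $\omega$ of exceptional items of class $j$, in two parts.

\emph{Carriers outside $\omega_{j+1}$.} The corresponding services lie in $\omega_j$. So these carriers lie in $\omega_j$ too, except possibly the last $j$-move before $\omega_j$. Writing $|\cdot|$ for length, their weight is at most $|\omega_j|-|\omega_{j+1}|+\lambda_j$. Summed over $j$, this is at most $|\omega|+\lambda_J\le2|\omega|$.

\emph{Carriers inside $\omega_{j+1}$.} Suppose that $\omega_{j+1}$ runs from position $p$ to position $p'$, and put $d=|p'-p|$ and $\xi=\xi_j(\omega)$. The $j$-moves in the rest of $\omega$ weigh at least $\lambda_J-d$. So those in $\omega_{j+1}$ weigh at most $d+\xi$.

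Both ends of $\omega_{j+1}$ are items of class above $j$ served on day $t$. By the definition of the windows, the $j$th strand at both ends is $t_j$. Let $i$ be the direction of $t_j$. The location of the walk's $j$th strand therefore changes by $(p'-p)\mathbf e_i$ along $\omega_{j+1}$. On the other hand, a $j$-move whose $j$th strand has direction $i'$ changes this location by $\pm\lambda_j\mathbf e_{i'}$. The stretches outside $j$-moves cause no net change, by (M2) and because $\omega_{j+1}$ avoids the root. Comparing $i$th coordinates modulo $2P$, and using $d\le P$, we see that the $j$-moves of direction $i$ weigh at least $d$.

Hence at most $\xi/\lambda_j$ of the $j$-moves in $\omega_{j+1}$ have another direction, and at most that many of its $(j+1)$-moves fail to be straight. The number of its $(j+1)$-moves is at least $d/\lambda_{j+1}$. The straight ones therefore contain $j$-moves of weight at least $d-m\xi$. The remaining $j$-moves of $\omega_{j+1}$ weigh at most $(m+1)\xi$, and they include all the carriers in question.

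Adding both parts over all $\omega$ and $j$, and using~\eqref{eq:excess}, we obtain
\[
\sum_{j=J-w}^{J-1}X_j\le2\Lambda+w(m+1)\Xi\le3\Lambda .
\]
One of these $w=6\nu$ terms is at most $\Lambda/(2\nu)$.
\end{proof}

Lemmas~\ref{lem:manyexc} and~\ref{lem:fewexc} give $\Lambda\ge\alpha U/4$. This proves (iii), and completes the proof of Theorem~\ref{thm:transfer}.

\subsection{Integrality gap and hardness}

We need hard instances of hitting set that have many disjoint solutions in the positive case. The next lemma combines the reduction of Lund and Yannakakis~\cite{LY} with the color symmetry used by Feige et al.~\cite{FHKS}. It starts from the following result of~\cite{FHKS}. For some $\delta>0$, it is NP-hard to distinguish $3$-colorable $5$-regular graphs from \emph{far} ones, in which every $3$-coloring leaves at least a $\delta$ fraction of the edges monochromatic.

\begin{lemma}\label{lem:hitting}
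Given $k\ge2$ and a $5$-regular graph $G$ on $n$ vertices, we can construct in time $n^{O(\log k)}2^{k^{O(1)}}$ integers $Q\le b=2^{O(k)}$ and a $b$-bounded hypergraph with $|A|=n^{O(\log k)}$, such that the following holds. If $G$ is $3$-colorable, then $A$ can be partitioned into $Q$ hitting sets. If $G$ is far, then every hitting set has size at least $k|A|/Q$.
\end{lemma}

\begin{proof}
Consider the following two-prover game. The first prover receives a uniform $u\in E(G)^\ell$, and answers with one of the $Q=6^\ell$ ways to color each of these edges properly. The second receives a uniform \emph{neighbor} $q\in V(G)^\ell$ of $u$, consisting of one endpoint of each edge, and answers with an element of $[3]^\ell$. They win if the restriction $\phi|_q$ of the first answer $\phi$ equals the second answer.

If $G$ is far, the game with $\ell=1$ has value at most $1-\delta/2$. By the parallel repetition theorem~\cite{Raz}, the value for general $\ell$ is then $2^{-\Omega(\ell)}$. Choose $\ell=O(\log k)$ so that this is less than $1/(32k^2)$.

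Let $\mathcal B$ be a family of subsets of $[3]^\ell$ such that, for any disjoint $X,X'$ of size at most $4k$, some member avoids $X$ and contains $X'$. A random subset handles each of the $2^{O(k\ell)}$ pairs with probability at least $2^{-8k}$. So greedy choice gives $|\mathcal B|=2^{O(k)}$ in time $2^{k^{O(1)}}$.

Let $A$ be the set of pairs $(u,\phi)$ of a question and an answer of the first prover. For each $q$, each ordered pair $u,u'$ of its $5^\ell$ neighbors (possibly equal), and each $B\in\mathcal B$, include the edge
\[
\{(u,\phi):\phi|_q\in B\}\ \cup\ \{(u',\phi'):\phi'|_q\notin B\}.
\]
This hypergraph is $2^{O(k)}$-bounded. Suppose $G$ has a proper $3$-coloring. Permuting the colors separately in the $\ell$ coordinates gives $Q$ perfect strategies. The answers of each strategy form a hitting set, and these sets partition $A$.

Conversely, suppose a hitting set has fewer than $k|A|/Q$ elements. It gives each $u$ a list of answers, of average size less than $k$. Pick $q$ uniformly, and two independent uniform neighbors $u,u'$ of it. With probability at least $\frac12$, both lists have size at most $4k$. Their restrictions to $q$ must then intersect, since otherwise some edge is missed. Let the first prover answer randomly from its list, and let the second use a random answer from the list of a random neighbor. They win with probability at least $1/(32k^2)$, so $G$ is not far.
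\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:irp}]
For the integrality gap, apply Theorem~\ref{thm:transfer} to the hypergraph of all $k$-subsets of $[2k]$, with $b=4^k$, $\alpha=\frac12$ and $Q=k$. Some fractional cover costs at most $U/k$, and every cover costs at least $U/16$.

For hardness, apply Theorem~\ref{thm:transfer} to the hypergraph of Lemma~\ref{lem:hitting}, with $\alpha=k/Q$. The optimum is at most $U/Q$ if $G$ is $3$-colorable, and at least $kU/(8Q)$ if $G$ is far.

In both cases, Lemma~\ref{lem:linear} with $c=U/Q$ gives an IRP instance with linear holding costs and a gap of at least $k/16$. Its size is $|A|^{2^{O(k)}}$. In the first case this means $\log\log NT=O(k)$, as required. In the second case, constant $k$ gives a deterministic polynomial time reduction, so every constant ratio is NP-hard. Taking $k=\lceil\log\log n\rceil$ gives a randomized reduction running in time $2^{\mathrm{polylog}\,n}$, again with $\log\log NT=O(k)$.
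\end{proof}

\end{document}
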